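\documentclass[11pt]{amsart}
\title[Holomorphic Riemannian metrics and solvmanifolds]
{Holomorphic Riemannian metrics and deformations of solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\begin{abstract}
We compute the holomorphic tensors on a class of torus bundles over a Kodaira surface in terms of characters and theta functions.
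This gives, in every dimension $n\ge 5$, a holomorphic Riemannian metric on a compact complex manifold which is nowhere locally homogeneous.
In every dimension $n\ge 6$ we deform a flat solvmanifold to manifolds which still carry holomorphic Riemannian metrics, but which admit no locally homogeneous holomorphic affine connection and are not locally modelled on any complex homogeneous space.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact complex manifold.
A holomorphic Riemannian metric on $X$ is a holomorphic section of ${\rm Sym}^{2}\Omega^{1}_{X}$ which is non-degenerate at every point.
It has a holomorphic Levi-Civita connection, and it trivializes the square of the canonical bundle.
It is called locally homogeneous if its local Killing fields span every tangent space.
The basic examples live on compact quotients of complex Lie groups and on the deformations of quotients of $SL_{2}(\C)$ found by Ghys \cite{Gh}, and they are locally homogeneous.

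Every scalar polynomial curvature invariant of such a metric is a holomorphic function on $X$, hence a constant, and in many cases this rigidity forces local homogeneity.
If $X$ is K\"ahler, then it is finitely covered by a torus (\cite{IKO}) and the metric is flat.
If $X$ has algebraic dimension zero, then the metric is locally homogeneous on a dense open set (\cite{Du1}).
On surfaces the curvature is constant.
In dimension three, Dumitrescu \cite{Du2} proved that every holomorphic Riemannian metric is locally homogeneous, and Dumitrescu and Zeghib \cite{DZ} proved that a finite cover of $X$ carries one of constant curvature.
In any dimension, Biswas and Dumitrescu \cite{BD2} proved that $\pi_{1}(X)$ is infinite.
It is conjectured (see \cite{BD2}, \cite{BD3}) that
\[
(\ast)\quad
\begin{array}{l}
\text{every holomorphic Riemannian metric on a compact}\\
\text{complex manifold is locally homogeneous.}
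\end{array}
\]
To our knowledge this was undecided in every dimension $n\ge 4$.

For holomorphic affine connections the analogue of $(\ast)$ fails on some elliptic surfaces of Kodaira dimension one (\cite{Du3}).
However, a compact complex surface with a holomorphic affine connection always has a flat one (\cite{IKO}).
So there is a weaker question, which asks for a uniformization of the manifold only:
\[
(\ast\ast)\quad
\begin{array}{l}
\text{does a compact complex manifold with a holomorphic affine}\\
\text{connection always admit a locally homogeneous one?}
\end{array}
\]

Our starting point is an idea of Kasuya \cite{Ka}.
On a solvmanifold he multiplies the monomials in an invariant frame by characters, and keeps those products which descend to the quotient.
They span a finite-dimensional algebra which controls the deformations.
If a holomorphic character happens to agree with a monodromy character on the lattice, then this algebra has non-invariant elements.
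This explains the non-invariant deformations of Nakamura manifolds (\cite{Na}, \cite{Ha}).

In this paper we disprove $(\ast)$ and answer $(\ast\ast)$ in the negative, by arranging the same coincidence of characters along the fibres of a Kodaira surface.
The holomorphic character is then not invariant under the remaining generator of the fundamental group, and the defect is corrected by a theta function.
We obtain a finite-dimensional description of the holomorphic tensors in which theta functions take the place of constants (Theorem \ref{model}).
We apply it to two classes of manifolds.
\begin{itemize}
\item Flat solvmanifolds of dimension $n\ge 5$. (Section \ref{flat})
\item Deformations of flat solvmanifolds of dimension $n\ge 6$. (Section \ref{deform})
\end{itemize}
In the first class we find holomorphic Riemannian metrics, arbitrarily close to a flat one, which are not locally homogeneous on any open set (Theorem \ref{five}).
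In the second class each deformed manifold has a holomorphic Riemannian metric and trivial canonical bundle.
Nevertheless it has no locally homogeneous holomorphic affine connection, and no holomorphic $(G,G/K)$-structure for any complex homogeneous space $G/K$ (Theorem \ref{main}, Corollary \ref{cor}).

The local form of the metrics in Section \ref{flat} is the classical one of Brinkmann \cite{Br}.
The use of the algebraic nature of Killing algebras in Section \ref{kill} is in the spirit of Gromov \cite{Gr}, but our proofs are elementary.
Our constructions do not decide $(\ast)$ in dimension $4$, nor $(\ast\ast)$ in dimensions $3$, $4$ and $5$.

\section{Notation and Conventions}

$\bullet$ Tensors, vector fields and affine connections are holomorphic.
Connections may have torsion.
For $1$-forms we write $\alpha\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$.

$\bullet$ A Killing field of a metric or a connection is a locally defined vector field whose flow preserves it.
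On a connected open set a Killing field is determined by its $1$-jet at one point, so the Killing fields form a finite-dimensional Lie algebra.

$\bullet$ We put $\ep=(3+\sqrt5)/2$, $\ell=\log\ep$, $\Lambda=\ell\Z+2\pi i\Z$ and $E=\C/\Lambda$.

$\bullet$ $T$ is the torus $\C^{2}/(\Z[i](1,1)+\Z[i](\ep,\ep^{-1}))$ with coordinates $y_{1},y_{2}$.
We write $\partial_{1},\partial_{2}$ for the corresponding vector fields.
Since $\ep^{\pm1}$ are the roots of $x^{2}-3x+1$, the map $(y_{1},y_{2})\mapsto(\ep y_{1},\ep^{-1}y_{2})$ is an automorphism of $T$.

$\bullet$ Objects on a quotient of $\C^{n}$ are written in the coordinates of $\C^{n}$.

\section{Tensors on torus bundles over a Kodaira surface}
\subsection{Torus bundles}
Consider the commuting automorphisms
\[
\sigma_{0}(z,w)=(z+\ell,\,w-2z),\qquad \rho_{0}(z,w)=(z,\,w+\ell)
\]
of $(\C/2\pi i\Z)^{2}$.
The quotient by the group which they generate is a primary Kodaira surface, fibred over $E$ by $z$.

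\begin{Assumption}\label{Ass}
$A$ is a compact complex torus and $M=(\C/2\pi i\Z)^{2}\times A$.
We are given commuting automorphisms $\sigma,\rho$ of $M$ and a vector space $V$ of $1$-forms on $M$ with the following properties.
\begin{enumerate}
\item $\sigma$ and $\rho$ cover $\sigma_{0}$ and $\rho_{0}$.
\item A basis of $V$ is a coframe of $M$, and $V$ is stable under $\sigma^{\ast}$ and $\rho^{\ast}$.
\item On $V$, the operator $U=\sigma^{\ast}$ is unipotent and $\rho^{\ast}=\ep^{H}e^{N}$, where $H$ is diagonalizable with integer eigenvalues, $N$ is nilpotent and $HN=NH$.
\end{enumerate}
\end{Assumption}

The map $({\rm Re}\,z,{\rm Re}\,w)\colon M\to\R^{2}$ is proper, and $\langle\sigma,\rho\rangle\cong\Z^{2}$ acts on $\R^{2}$ freely, properly and cocompactly.
Hence
\[
X=M/\langle\sigma,\rho\rangle
\]
is a compact complex manifold.
Its universal cover is $\C^{n}$ with $n=2+\dim A$.
We denote the group of deck transformations by $\Gamma$.

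The operator $U$ commutes with $\rho^{\ast}$, hence with $H$ and $N$ by the Jordan decomposition.
We let $U$ act diagonally on $V^{\otimes r}$, and we let $H$ and $N$ act as derivations.
Then (3) holds on $V^{\otimes r}$ as well.
By (2), a covariant $r$-tensor on $M$ or on $\C^{n}$ is the same as a function with values in $V^{\otimes r}$.

\subsection{Theta functions}
Let $W$ be a finite-dimensional vector space with a unipotent operator $U$.
For $k\in\Z$, let $\Theta_{k}(W)$ be the space of entire maps $F\colon\C\to W$ such that
\[
F(z+2\pi i)=F(z),\qquad UF(z+\ell)=e^{2kz}F(z).
\]
For $W=\C$ we write $\Theta_{k}$.

\begin{lemma}\label{theta}
We have $\dim\Theta_{k}(W)=2k\dim W$ for $k>0$, and $\Theta_{k}(W)=0$ for $k<0$.
The space $\Theta_{0}(W)$ consists of the constants fixed by $U$.
\end{lemma}
\begin{proof}
For $F=\sum c_{j}e^{jz}$ the second equation reads $c_{j-2k}=\ep^{j}Uc_{j}$.
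If $k=0$, then $c_{j}=0$ for $j\neq0$ and $Uc_{0}=c_{0}$.
If $k\neq 0$, it is equivalent to
\[
c_{j+2km}=\ep^{-mj-km(m+1)}U^{-m}c_{j}\qquad(m\in\Z).
\]
Here $U^{-m}c_{j}$ is a polynomial in $m$.
So for $k>0$ the series converges for any choice of $c_{0},\dots,c_{2k-1}$, and for $k<0$ it diverges unless it is zero.
\end{proof}

\begin{lemma}\label{ell}
Let $k>0$ and $0\neq\vt\in\Theta_{k}$.
Then $P=(\vt'/\vt)'$ is a non-constant elliptic function for $\Lambda$.
The field $\C(P,P')$ does not embed over $\C$ into a field of rational functions $\C(x_{1},\dots,x_{m})$.
\end{lemma}
\begin{proof}
The function $\vt'/\vt$ has period $2\pi i$ and increases by $2k$ under $z\mapsto z+\ell$.
Hence $P$ is elliptic, and $\vt'/\vt$ is not a polynomial of degree at most one.
So $P$ is not constant.

Let $C$ be the smooth projective curve with function field $\C(P,P')$.
If this field embeds into $\C(x_{1},\dots,x_{m})$, then $C$ is dominated by an affine space, and so $C\cong\mathbb{P}^{1}$.
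Then the rational $1$-form $dP/P'$ on $C$ has a pole.
But its pull-back by the surjection $E\to C$ is $dz$, which has none.
\end{proof}

\subsection{The finite-dimensional model}
The next lemma is the selection rule for characters.

\begin{lemma}\label{select}
Let $F\colon\C^{2}\to V^{\otimes r}$ be entire and not identically zero.
Suppose that
\[
F(z,w+2\pi i)=aF(z,w),\qquad \ep^{H}e^{N}F(z,w+\ell)=c(z)F(z,w)
\]
for a constant $a\neq0$ and an entire function $c$.
Then $c$ is constant and $NF=0$.
If $a=1$ and $c=1$, then $F$ is a finite sum $\sum e^{kw}F_{k}(z)$ with $HF_{k}=-kF_{k}$ and $NF_{k}=0$.
\end{lemma}
\begin{proof}
Choose $\mu$ with $e^{2\pi i\mu}=a$, taking $\mu=0$ if $a=1$.
Expand $F=\sum_{k\in\Z} e^{(k+\mu)w}F_{k}(z)$.
Then
\[
\ep^{H}e^{N}F_{k}(z)=c(z)\ep^{-k-\mu}F_{k}(z).
\]
Wherever $F_{k}(z)\neq0$, the number $c(z)\ep^{-k-\mu}$ is one of the finitely many eigenvalues of $\ep^{H}e^{N}$.
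So $c$ is constant and only finitely many $F_{k}$ are non-zero.
An eigenvector of $\ep^{H}e^{N}$ is fixed by the unipotent part $e^{N}$, and is an eigenvector of $\ep^{H}$ with the same eigenvalue.
This gives the remaining assertions.
\end{proof}

\begin{theorem}\label{model}
Let $X$ be as in Assumption \ref{Ass}, and put
\[
W^{r}_{k}=\{v\in V^{\otimes r}\mid Hv=-kv,\ Nv=0\}.
\]
Then
\[
H^{0}\bigl(X,(\Omega^{1}_{X})^{\otimes r}\bigr)=\bigoplus_{k\ge0}e^{kw}\,\Theta_{k}(W^{r}_{k}).
\]
\end{theorem}
\begin{proof}
A tensor on $X$ is a holomorphic map $F\colon M\to V^{\otimes r}$ which is invariant, as a tensor, under $\rho$ and $\sigma$.
It is constant along the compact factor $A$.
By Lemma \ref{select}, it is $\rho$-invariant exactly when $F=\sum e^{kw}F_{k}(z)$ with $F_{k}$ taking values in $W^{r}_{k}$.
The space $W_{k}^{r}$ is stable under $U$, and
\[
\sigma^{\ast}\bigl(e^{kw}F_{k}(z)\bigr)=e^{kw}e^{-2kz}\,UF_{k}(z+\ell).
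\]
So $F$ is $\sigma$-invariant exactly when $F_{k}\in\Theta_{k}(W^{r}_{k})$ for every $k$.
The terms with $k<0$ vanish by Lemma \ref{theta}.
\end{proof}

A non-zero $\vt\in\Theta_{1}$ has zeros, because $(\vt'/\vt)'$ has poles.
So the terms with $k>0$ produce tensors which vanish on divisors.
This already affects connections in dimension four.

\begin{example}\label{four}
Let $A=T$.
Let $\sigma$ act trivially on $T$, and let $\rho$ act on $T$ by $(y_{1},y_{2})\mapsto(\ep y_{1},\ep^{-1}y_{2})$.
Take $V=\langle dz,dw,dy_{1},dy_{2}\rangle$.
Then $X$ is a fourfold with trivial canonical bundle, and the standard flat connection $\nabla^{0}$ of $\C^{4}$ descends to $X$.
For $0\neq\vt\in\Theta_{1}$ put $f=(e^{w}\vt(z))^{3}$.
The tensor $f\,dy_{2}\otimes dy_{2}\otimes\partial_{1}$ is $\Gamma$-invariant, so adding it to $\nabla^{0}$ gives a torsion-free connection on $X$.
Up to skew-symmetry, its only non-zero curvature components are
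\[
R(\partial_{z},\partial_{2})\partial_{2}=f_{z}\partial_{1},\qquad R(\partial_{w},\partial_{2})\partial_{2}=3f\partial_{1}.
\]
Thus $R$ vanishes exactly on the divisor $\vt(z)=0$, and the connection is not locally homogeneous.
\end{example}

\begin{remark}
In Example \ref{four}, in Section \ref{flat}, and for $\vt=0$ in Section \ref{deform}, the maps $\sigma$ and $\rho$ are time-one maps of affine vector fields on $\C^{n}$.
These two fields, the translations along $A$ and the imaginary translations of $z$ and $w$ span a real solvable Lie algebra.
Its group contains $\Gamma$ and acts holomorphically and simply transitively on $\C^{n}$.
So in these cases $X$ is a solvmanifold with an invariant complex structure.
The proofs below do not use this.
\end{remark}

\section{Metrics on flat solvmanifolds}\label{flat}
Let $n\ge5$.
Take a torus $A'$ of dimension $n-5$ with linear coordinates $t=(t_{j})$, and put $A=E\times T\times A'$ with coordinates $(p,y_{1},y_{2},t)$.
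Define
\begin{align*}
\sigma(z,w,p,y_{1},y_{2},t)&=(z+\ell,\ w-2z,\ p-2w+2z,\ y_{1},\ y_{2},\ t),\\
\rho(z,w,p,y_{1},y_{2},t)&=(z,\ w+\ell,\ p,\ \ep y_{1},\ \ep^{-1}y_{2},\ t).
\end{align*}
These are automorphisms of $M$, because $2\pi i\in\Lambda$.
On $\C^{n}$ the maps $\sigma\rho$ and $\rho\sigma$ differ by the translation of $p$ by $2\ell\in\Lambda$, so they agree on $M$.
Assumption \ref{Ass} holds with $V$ spanned by the differentials of the coordinates and $N=0$.
The operator $H$ has eigenvalue $1$ on $dy_{1}$, eigenvalue $-1$ on $dy_{2}$, and eigenvalue $0$ on the other differentials.

We have
\[
2\,dz\,(dp-2\,dw+2\,dz)-(dw-2\,dz)^{2}=2\,dz\,dp-dw^{2}.
\]
Hence the flat metric
\[
g_{0}=2\,dz\,dp-dw^{2}+2\,dy_{1}dy_{2}+\sum dt_{j}^{2}
\]
descends to $X$.
The tensor $dy_{2}^{2}$ lies in $W^{2}_{2}$ and is fixed by $U$.
By Theorem \ref{model}, for every $\vt$ in the four-dimensional space $\Theta_{2}$ we get a tensor
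\[
g_{\vt}=g_{0}+f\,dy_{2}^{2},\qquad f=e^{2w}\vt(z),
\]
on $X$.
It has the same determinant as $g_{0}$, so it is a holomorphic Riemannian metric.

\begin{theorem}\label{five}
Let $0\neq\vt\in\Theta_{2}$.
Then every Killing field $\zeta$ of $g_{\vt}$ satisfies $\zeta z=0$.
In particular $g_{\vt}$ is not locally homogeneous on any open subset of $X$, and $(\ast)$ fails in every dimension $n\ge5$.
\end{theorem}
\begin{proof}
We have $f_{w}=2f$.
The non-zero covariant derivatives of coordinate vector fields are
\[
\nabla_{\partial_{2}}\partial_{2}=-\tfrac12f_{z}\partial_{p}+\tfrac12f_{w}\partial_{w},\qquad
\nabla_{\partial_{a}}\partial_{2}=\nabla_{\partial_{2}}\partial_{a}=\tfrac12f_{a}\partial_{1}\quad(a=z,w).
\]
Hence
\[
\nabla dz=0,\qquad\nabla dy_{2}=0,\qquad\nabla dw=-f\,dy_{2}^{2}.
\]
Up to skew-symmetry, the non-zero curvature components are
\[
R(\partial_{a},\partial_{2})\partial_{2}=-\tfrac12f_{za}\partial_{p}+\tfrac12f_{wa}\partial_{w},\qquad
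R(\partial_{a},\partial_{2})\partial_{b}=\tfrac12f_{ab}\partial_{1},
\]
where $a,b\in\{z,w\}$.
So
\[
\Ric=\tfrac12f_{ww}\,dy_{2}^{2}=2f\,dy_{2}^{2}.
\]

Put $P=(\vt'/\vt)'$, and work on the dense open set where $\vt$ and $P$ do not vanish.
The equation $\nabla\Ric=\lambda\otimes\Ric$ determines the $1$-form
\[
\lambda=df/f=2\,dw+(\vt'/\vt)\,dz.
\]
Then
\[
Q=\nabla\lambda+\Ric=P\,dz^{2}.
\]
The equation $\nabla Q=\mu\otimes Q$ determines $\mu=(P'/P)\,dz$.
Finally the equation $\mu\otimes\mu=I\,Q$ determines the function
\[
I=(P')^{2}/P^{3}.
\]
Each of these objects is defined by the metric alone, so $\zeta I=0$ for every Killing field $\zeta$.

By Lemma \ref{ell}, $P$ is a non-constant elliptic function, so it has a zero of some order $m\ge1$.
There $I$ has a pole of order $m+2$.
Thus $I$ is a non-constant function of $z$, and $\zeta z=0$.
\end{proof}

\section{Finite-dimensional Lie algebras of vector fields}\label{kill}
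The manifolds of Section \ref{flat} also carry the flat metric $g_{0}$.
To rule out all locally homogeneous structures on a manifold we need an obstruction which does not depend on a particular metric.
We show here that a theta function cannot be a coefficient in a transitive finite-dimensional Lie algebra.

Let $\mathcal E$ be the field of germs at $0\in\C$ of quotients of exponential polynomials $\sum_{j} a_{j}(\tau)e^{\mu_{j}\tau}$, where $a_{j}\in\C[\tau]$ and $\mu_{j}\in\C$.
It is closed under differentiation.
Any finite subset of $\mathcal E$ lies in a field $\C(\tau,e^{\lambda_{1}\tau},\dots,e^{\lambda_{m}\tau})$, where $\lambda_{1},\dots,\lambda_{m}$ is a basis of the additive group generated by the exponents which occur.
This is a field of rational functions in $m+1$ variables, because distinct exponentials are linearly independent over $\C[\tau]$.

\begin{lemma}\label{exp}
Let $\g$ be a finite-dimensional Lie algebra of vector fields on a complex manifold.
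Let $\kappa_{1},\dots,\kappa_{m}\in\g$ be linearly independent at every point, and suppose that $\sum f_{j}\kappa_{j}\in\g$ for holomorphic functions $f_{j}$.
If $x(\tau)$ is an integral curve of some $\zeta\in\g$, then $f_{j}(x(\tau))\in\mathcal E$ for all $j$.
\end{lemma}
\begin{proof}
Let $\Phi_{\tau}$ be the local flow of $\zeta$.
For $\kappa\in\g$ put
\[
\kappa^{\sharp}(\tau)=(d\Phi_{\tau})^{-1}\kappa(x(\tau))\in T_{x(0)}.
\]
Then $\frac{d}{d\tau}\kappa^{\sharp}=[\zeta,\kappa]^{\sharp}$.
So $\kappa^{\sharp}(\tau)$ is the value of $e^{\tau\,{\rm ad}\,\zeta}\kappa$ at $x(0)$, and its components are exponential polynomials.
For $\kappa=\sum f_{j}\kappa_{j}$ we have $\kappa^{\sharp}(\tau)=\sum f_{j}(x(\tau))\kappa_{j}^{\sharp}(\tau)$, and the vectors $\kappa_{j}^{\sharp}(\tau)$ are linearly independent.
The lemma follows by Cramer's rule.
\end{proof}

\begin{proposition}\label{obst}
Let $0\neq\vt\in\Theta_{1}$ and $s=e^{w}\vt(z)$.
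Let $\g$ be a finite-dimensional Lie algebra of vector fields on an open subset of $\C^{n}$, where $z$ and $w$ are two of the coordinates.
Suppose that $\g$ contains pointwise independent fields $\kappa_{1},\kappa_{2},\kappa_{3}$ together with $z\kappa_{1}+w\kappa_{2}+s\kappa_{3}$.
Then $\zeta z=0$ for every $\zeta\in\g$.
\end{proposition}
\begin{proof}
Otherwise there is a point where $\zeta z\neq0$ and $s\neq0$.
Let $z(\tau)$, $w(\tau)$, $s(\tau)$ be the values of $z,w,s$ along the integral curve of $\zeta$ through this point.
They lie in $\mathcal E$ by Lemma \ref{exp}, and $\dot z\neq0$.
Since
\[
\dot s/s=\dot w+(\vt'/\vt)(z)\,\dot z,
\]
we get $(\vt'/\vt)(z(\tau))\in\mathcal E$.
Differentiating and dividing by $\dot z$ gives $P(z(\tau))\in\mathcal E$, and doing so again gives $P'(z(\tau))\in\mathcal E$, where $P=(\vt'/\vt)'$.
As $z(\tau)$ is not constant, substituting it embeds $\C(P,P')$ into a field of rational functions.
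This contradicts Lemma \ref{ell}.
\end{proof}

We also need to encode a space of vector fields by a single tensor.
Let $\nabla$ be an affine connection on a connected complex manifold, and let $\zeta_{1},\dots,\zeta_{m}$ be a basis of a space $\g$ of vector fields.
Put $j^{r}\zeta=(\zeta,\nabla\zeta,\dots,\nabla^{r}\zeta)$, which is a section of a direct sum of tensor bundles.
In the $m$-th exterior power of this bundle, consider the Wronskian
\[
\Omega_{r}=j^{r}\zeta_{1}\wedge\dots\wedge j^{r}\zeta_{m}.
\]
A holomorphic vector field is determined by its Taylor series at one point, so $\Omega_{r}$ is not identically zero for large $r$.

\begin{lemma}\label{wron}
Suppose that $\Omega_{r}$ is not identically zero.
If $\kappa$ is a Killing field of $\nabla$ with $L_{\kappa}\Omega_{r+1}=0$, then $[\kappa,\g]\subset\g$.
\end{lemma}
\begin{proof}
Since $\kappa$ is Killing, we have $L_{\kappa}j^{r+1}\zeta=j^{r+1}[\kappa,\zeta]$.
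Fix $h$ and put $\zeta'=[\kappa,\zeta_{h}]$.
Taking the wedge product of the equation $L_{\kappa}\Omega_{r+1}=0$ with $j^{r+1}\zeta_{h}$, we get $\Omega_{r+1}\wedge j^{r+1}\zeta'=0$.
So on a connected open set where $\Omega_{r}\neq0$ we have
\[
j^{r+1}\zeta'=\sum a_{l}\,j^{r+1}\zeta_{l}
\]
for holomorphic functions $a_{l}$.
Differentiate the components of order at most $r$ and compare with the next ones.
This gives $\sum da_{l}\otimes j^{r}\zeta_{l}=0$.
Hence the $a_{l}$ are constant, and $\zeta'\in\g$ by the identity theorem.
\end{proof}

\section{Deformations without locally homogeneous structures}\label{deform}
\subsection{The family}
Let $n\ge6$.
Take a torus $A'$ of dimension $n-6$ with linear coordinates $t=(t_{j})$, and put $A=E\times E\times T\times A'$ with coordinates $(p,q,y_{1},y_{2},t)$.
For $\vt\in\Theta_{1}$ put $s=e^{w}\vt(z)$.
This function is defined on $(\C/2\pi i\Z)^{2}$ and satisfies
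\begin{equation}\label{s}
s\circ\sigma_{0}=s,\qquad s\circ\rho_{0}=\ep s.
\end{equation}
Define
\begin{align*}
\sigma(z,w,p,q,y_{1},y_{2},t)&=(z+\ell,\ w-2z,\ p,\ q-2p,\ y_{1},\ y_{2},\ t),\\
\rho(z,w,p,q,y_{1},y_{2},t)&=(z,\ w+\ell,\ p+z,\ q+w,\ \ep(y_{1}+s),\ \ep^{-1}y_{2},\ t).
\end{align*}
These are automorphisms of $M$.
By \eqref{s}, the maps $\sigma\rho$ and $\rho\sigma$ of $\C^{n}$ differ only by the translation of $p$ by $\ell\in\Lambda$, so they agree on $M$.
We put
\[
X_{\vt}=M/\langle\sigma,\rho\rangle .
\]
The quotient of $M\times\Theta_{1}$ by $\Z^{2}$ is a holomorphic family over $\Theta_{1}\cong\C^{2}$ with fibres $X_{\vt}$.
It deforms the solvmanifold $X_{0}$ by composing $\rho$ with the time-one map of $s\,\partial_{1}$, which is a non-invariant vector field on $X_{0}$.

Put
\[
\eta=dy_{1}-s_{z}\,dp-s_{w}\,dq,\qquad V=\langle dz,\,dw,\,dp,\,dq,\,\eta,\,dy_{2},\,dt_{j}\rangle.
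\]

\begin{proposition}\label{metric}
These data satisfy Assumption \ref{Ass}, where
\[
H\eta=\eta,\qquad H\,dy_{2}=-dy_{2},\qquad N\,dp=dz,\qquad N\,dq=dw,
\]
and $H$ and $N$ vanish on the other basis elements.
The canonical bundle of $X_{\vt}$ is trivial, and
\[
g=2(dz\,dq-dw\,dp)+2\,\eta\,dy_{2}+\sum dt_{j}^{2}
\]
is a holomorphic Riemannian metric on $X_{\vt}$.
It is flat for $\vt=0$.
\end{proposition}
\begin{proof}
Differentiating \eqref{s} gives
\[
s_{w}\circ\sigma_{0}=s_{w},\qquad s_{z}\circ\sigma_{0}=s_{z}+2s_{w},\qquad s_{z}\circ\rho_{0}=\ep s_{z},\qquad s_{w}\circ\rho_{0}=\ep s_{w}.
\]
Hence
\begin{align*}
\sigma^{\ast}\eta&=dy_{1}-(s_{z}+2s_{w})\,dp-s_{w}(dq-2\,dp)=\eta,\\
\rho^{\ast}\eta&=\ep\bigl(dy_{1}+ds-s_{z}(dp+dz)-s_{w}(dq+dw)\bigr)=\ep\eta.
\end{align*}
The action on the other basis elements is read off from the definitions, and Assumption \ref{Ass} follows.
The form $dz\,dq-dw\,dp$ is preserved by the substitution $(dw,dq)\mapsto(dw-2dz,\,dq-2dp)$ and by the substitution $(dp,dq)\mapsto(dp+dz,\,dq+dw)$.
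So $g$ descends to $X_{\vt}$.
It has constant coefficients and non-zero determinant in the coframe, which for $\vt=0$ consists of the differentials of the coordinates.
Finally $\sigma^{\ast}$ and $\rho^{\ast}$ have determinant $1$ on $V$, so the canonical bundle is trivial.
\end{proof}

\subsection{Symmetries of all tensors}
Let $\mathfrak a$ be the space of vector fields on $\C^{n}$ spanned by
\[
\partial_{p},\qquad\partial_{q},\qquad\partial_{1},\qquad\xi=z\,\partial_{p}+w\,\partial_{q}+s\,\partial_{1}.
\]
These four fields commute, and they annihilate $z$, $w$ and $t$.
The first three preserve the coframe.
For the fourth we have $L_{\xi}dp=dz$, $L_{\xi}dq=dw$ and
\[
L_{\xi}\eta=ds-s_{z}\,dz-s_{w}\,dw=0.
\]
Thus $L_{\xi}=N$ on $V$, and so $\mathfrak a$ consists of Killing fields of $g$.
By Theorem \ref{model}, it annihilates every tensor on $X_{\vt}$.
We need this also for tensors with values in a flat line bundle.

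\begin{lemma}\label{semi}
Let $F$ be a tensor on $\C^{n}$ such that $\gamma^{\ast}F=\chi(\gamma)F$ for all $\gamma\in\Gamma$, where $\chi\colon\Gamma\to\C^{\ast}$ is a character.
Then $L_{\kappa}F=0$ for all $\kappa\in\mathfrak a$.
\end{lemma}
\begin{proof}
Lowering indices with $g$, we may assume that $F$ is a non-zero function with values in $V^{\otimes r}$.
For fixed $(z,w)$, each component of $F$ is a section of the flat line bundle on $A$ defined by $\chi$.
Such a section is either zero or nowhere zero.
In the second case its logarithmic differential is a holomorphic $1$-form on $A$, so it is a constant multiple of $e^{\lambda}$ for a linear form $\lambda$.
The form $\lambda$ is determined by $\chi$, since a complex linear form with imaginary values on a full lattice is zero.
Therefore
\[
F=e^{\lambda}F^{1}(z,w),\qquad \lambda=\lambda_{p}p+\lambda_{q}q+\lambda_{1}y_{1}+\lambda_{2}y_{2}+\lambda'(t).
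\]

Comparing the dependence on $y_{1}$ and $y_{2}$ in $\rho^{\ast}F=\chi(\rho)F$, we get $\lambda_{1}=\lambda_{2}=0$.
Comparing the dependence on $p$ in $\sigma^{\ast}F=\chi(\sigma)F$, we get $\lambda_{q}=0$.
The equation $\rho^{\ast}F=\chi(\rho)F$ now reads
\[
\ep^{H}e^{N}F^{1}(z,w+\ell)=\chi(\rho)e^{-\lambda_{p}z}F^{1}(z,w).
\]
The translation $w\mapsto w+2\pi i$ belongs to $\Gamma$, so it multiplies $F^{1}$ by a constant.
By Lemma \ref{select}, $\lambda_{p}=0$ and $NF^{1}=0$.
Thus $F=e^{\lambda'(t)}F^{1}(z,w)$.
This is annihilated by $\partial_{p}$, $\partial_{q}$ and $\partial_{1}$, and $L_{\xi}F=NF=0$.
\end{proof}

\subsection{Non-existence of locally homogeneous structures}

\begin{theorem}\label{main}
Let $0\neq\vt\in\Theta_{1}$.
\begin{enumerate}
\item Every Killing field $\zeta$ of every holomorphic affine connection on $X_{\vt}$ satisfies $\zeta z=0$.
\item Let $\g$ be a finite-dimensional Lie algebra of holomorphic vector fields on the universal cover of $X_{\vt}$ which is stable under $\Gamma$.
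Then $\zeta z=0$ for every $\zeta\in\g$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\nabla$ be the Levi-Civita connection of $g$.
It is preserved by $\Gamma$ and by $\mathfrak a$.

(1) Any connection $D$ on $X_{\vt}$ differs from $\nabla$ by a tensor on $X_{\vt}$.
By Lemma \ref{semi}, $\mathfrak a$ consists of Killing fields of the lift of $D$ to $\C^{n}$.
So the Killing algebra of $D$ on any connected open subset of $\C^{n}$ is finite-dimensional and contains $\partial_{p},\partial_{q},\partial_{1}$ and $z\,\partial_{p}+w\,\partial_{q}+s\,\partial_{1}$.
The assertion follows from Proposition \ref{obst}.

(2) We may assume that $\g\neq0$.
Form the Wronskians of a basis of $\g$ with respect to $\nabla$, and take $r$ such that $\Omega_{r}$ is not identically zero.
We have $\gamma^{\ast}\Omega_{r+1}=\chi(\gamma)\Omega_{r+1}$, where $\chi(\gamma)$ is the determinant of $\gamma^{\ast}$ on $\g$.
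An exterior power of a direct sum of tensor bundles embeds naturally into a direct sum of tensor bundles.
So Lemma \ref{semi} gives $L_{\kappa}\Omega_{r+1}=0$ for $\kappa\in\mathfrak a$, and Lemma \ref{wron} gives $[\mathfrak a,\g]\subset\g$.
Since $\mathfrak a$ is abelian, $\g+\mathfrak a$ is a finite-dimensional Lie algebra.
The assertion follows from Proposition \ref{obst} applied to $\g+\mathfrak a$.
\end{proof}

\begin{corollary}\label{cor}
For every $n\ge6$ there is a compact complex $n$-fold $X_{0}$ with a flat holomorphic Riemannian metric which has arbitrarily small deformations $X_{\vt}$ with the following properties.
\begin{itemize}
\item $X_{\vt}$ has trivial canonical bundle and a holomorphic Riemannian metric.
\item No holomorphic affine connection and no holomorphic Riemannian metric on $X_{\vt}$ is locally homogeneous on any open set.
\item $X_{\vt}$ has no holomorphic $(G,G/K)$-structure, for any complex Lie group $G$ and closed complex subgroup $K$.
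\end{itemize}
In particular the answer to $(\ast\ast)$ is negative.
\end{corollary}
\begin{proof}
Take $0\neq\vt\in\Theta_{1}$.
The first assertion is Proposition \ref{metric}.
The second follows from Theorem \ref{main} (1), since the Killing fields of a metric preserve its Levi-Civita connection.

Suppose that $X_{\vt}$ has a $(G,G/K)$-structure.
Pull back the fundamental vector fields of $G$ by the developing map.
They form a finite-dimensional Lie algebra on $\C^{n}$ which spans every tangent space.
It is stable under $\Gamma$, because the developing map is equivariant.
This contradicts Theorem \ref{main} (2).
\end{proof}

\begin{example}
The series
\[
\vt(z)=\sum_{m\in\Z}\ep^{-m(m+1)}e^{2mz}
\]
belongs to $\Theta_{1}$.
For $n=6$ and any $c\neq0$, the manifold $X_{c\vt}$ has the properties of Corollary \ref{cor}, and its metric is
\[
g=2(dz\,dq-dw\,dp)+2\bigl(dy_{1}-c\,e^{w}\vt'(z)\,dp-c\,e^{w}\vt(z)\,dq\bigr)\,dy_{2}.
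\]
\end{example}

\begin{remark}
The bound in Theorem \ref{main} (1) is attained.
Indeed $\partial_{p}$, $\partial_{q}$, $\partial_{1}$, $\partial_{2}$, the fields $\partial_{t_{j}}$ and $\partial_{w}+y_{1}\partial_{1}-y_{2}\partial_{2}$ are Killing fields of $g$.
So the Killing fields of $g$ span exactly the tangent spaces to the fibres of $z\colon X_{\vt}\to E$.
\end{remark}

\end{document}
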